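\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\cN}{\mathcal{N}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\uH}{\underline{\mathcal{H}}}
\newcommand{\fU}{\mathfrak{U}}
\newcommand{\fV}{\mathfrak{V}}
\newcommand{\fW}{\mathfrak{W}}
\newcommand{\ddc}{\mathrm{dd}^{\mathrm{c}}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\NS}{NS}

\title[Topological invariance of asymptotic cohomology]{Topological invariance of asymptotic cohomology on compact K\"ahler manifolds}
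\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a compact K\"ahler manifold. We show that the asymptotic cohomology $\widehat h^q(X,L)$ of a holomorphic line bundle depends only on $c_1(L)\in H^2(X,\mathbb{Z})$, in every degree $q$ and with an optimal error term. This answers the K\"ahler case of Demailly's question on topological invariance. We also prove that $\widehat h^q$ is locally Lipschitz on the real N\'eron--Severi space when a generically finite cover of $X$ has a K\"ahler class with rational periods on spheres.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{Background}
Let $X$ be a connected compact complex manifold of dimension $n\geq 1$. The \emph{asymptotic cohomology} of a holomorphic line bundle $L$ on $X$ is
\[
\widehat h^q(X,L):=\limsup_{k\to\infty}\frac{n!}{k^n}\,h^q(X,L^k).
\]
For $q=0$ this is the volume of $L$. When $X$ is projective, K\"uronya \cite{Kur06} proved that $\widehat h^q$ depends only on the numerical class of $L$, and that it extends continuously to the real N\'eron--Severi space.

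Demailly \cite{Dem10,Dem11} studied these functions on general compact complex manifolds, in connection with the holomorphic Morse inequalities. He proved Lipschitz continuity in the directions spanned by divisors. He raised the question whether, without projectivity, $\widehat h^q(X,L)$ is still determined by the first Chern class of $L$, and whether it varies continuously with this class. For $q=0$ and $X$ K\"ahler, both properties follow from the work of Boucksom \cite{Bou02}.

In higher degrees, the known arguments write the quotient of two line bundles as a difference of effective divisors and estimate the cohomology of these divisors. A K\"ahler manifold may have no divisors at all. On a general complex torus of dimension at least two, for instance, no non-trivial flat line bundle has a non-zero meromorphic section. In this paper, we replace meromorphic sections by sections with values in a finite von Neumann algebra.

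\subsection{Main results}
Fix a norm on the Bott--Chern space $H^{1,1}_{\mathrm{BC}}(X,\mathbb{R})$ and write $\|L\|$ for the norm of the first Chern class of $L$. Recall that $X$ lies in the \emph{Fujiki class} if it is bimeromorphic to a compact K\"ahler manifold.

\begin{maintheorem}\label{thm:A}
Assume that $X$ is K\"ahler, or more generally lies in the Fujiki class. There is a constant $C$ such that
\begin{equation}\label{eq:A}
\left|h^q(X,L)-h^q(X,L')\right|\leq C(1+\|L\|)^{n-1}
\end{equation}
for all $q$ and all line bundles $L,L'$ with $c_1(L)=c_1(L')$ in $H^2(X,\mathbb{Z})$. In particular, $\widehat h^q(X,L)$ depends only on the topological line bundle underlying $L$.
\end{maintheorem}

The exponent in \eqref{eq:A} is optimal. Let $X=B\times E$ with $B$ projective and $E$ an elliptic curve. Let $L$ be pulled back from an ample line bundle on $B$, and $P$ from a non-trivial flat line bundle on $E$. Then $h^0(X,L^k)$ grows like $k^{n-1}$, while $h^0(X,L^k\otimes P)=0$.

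Our second result concerns continuity. Call a compact K\"ahler manifold $Y$ \emph{spherically rational} if some K\"ahler class takes rational values on the image of $\pi_2(Y)\to H_2(Y,\mathbb{Z})$.

\begin{maintheorem}\label{thm:B}
Assume that there is a generically finite surjective holomorphic map $Y\to X$ with $Y$ spherically rational. There is a constant $C$ such that
\begin{equation}\label{eq:B}
\left|h^q(X,L)-h^q(X,L')\right|\leq C\left(1+\|L'\otimes L^{-1}\|\right)\left(1+\|L\|+\|L'\|\right)^{n-1}
\end{equation}
for all $q$ and all line bundles $L,L'$. Consequently, $\widehat h^q$ depends only on the real Chern class, and it extends to a locally Lipschitz function on $\NS(X)_{\mathbb{R}}$, positively homogeneous of degree $n$.
\end{maintheorem}

Projective manifolds are spherically rational, and so are all compact K\"ahler manifolds with $\pi_2=0$. If $Y'\to Y$ is a projective morphism of compact manifolds and $Y$ is spherically rational, then so is $Y'$: add the Chern class of a relatively ample line bundle to a large integer multiple of the given K\"ahler class. Thus Theorem~\ref{thm:B} applies to aspherical K\"ahler manifolds, to manifolds projective over a complex torus, and to resolutions of finite quotients of these. Among them are the blow-ups of tori which Voisin \cite{Voi04} showed not to have the homotopy type of a projective manifold.

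We do not prove continuity on an arbitrary K\"ahler manifold. Outside the setting of Theorem~\ref{thm:B}, we also do not treat twists by line bundles whose Chern class is a non-zero torsion element. The question whether the upper limit defining $\widehat h^q$ is a limit is not addressed here.

\subsection{Strategy of the proofs}
Both theorems are deduced from a comparison result, Theorem~\ref{thm:comp}. It concerns holomorphic bundles whose fibers are Hilbert modules of finite rank over a finite von Neumann algebra $\cN$. If a morphism $\theta$ between two such bundles is invertible at one point, then after twisting by $L$, the $\cN$-dimensions of their cohomology groups differ by $O((1+\|L\|)^{n-1})$.

\textbf{The proof of} Theorem~\ref{thm:comp}.
The set where $\theta$ is not invertible may have interior points, so there is no divisor to restrict to. We work instead with jets of order comparable to $\kappa=1+\|L\|$. The logarithm of the Fuglede--Kadison determinant of $\theta$ on these jets is $O(\kappa^n)$. Hence the singular values below $e^{-\kappa}$ occupy a dimension $O(\kappa^{n-1})$. We divide by $\theta$ away from them, and absorb the remainder by the Schwarz lemma. The use of jets goes back to Siegel \cite{Sie55}, and the comparison of nested covers to Cartan--Serre \cite{CS53}. Counting small singular values by a determinant is a device from L\"uck's approximation theorem \cite{Luc94}.

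\textbf{The proofs of} Theorem~\ref{thm:A} and Theorem~\ref{thm:B}.
A non-integral class on $X$ may become the curvature of a line bundle on an infinite covering, on which the deck group acts projectively. This idea is due to Gromov \cite{Gro91}, following Vafa and Witten. For $L^2$-cohomology of coherent sheaves on coverings, see Eyssidieux \cite{Eys00} and Campana--Demailly \cite{CD01}. Poincar\'e series on the covering supply the morphisms $\theta$; for a torus they are versions of quantum theta functions \cite{Man01}. In this way we compare two different line bundles with one and the same Hilbert bundle.

\subsection{Structure of the paper}
In Section~\ref{sec:pre}, we recall dimensions and determinants over finite von Neumann algebras and set up the cohomology groups.

In Section~\ref{sec:comp}, we prove the comparison theorem.

In Section~\ref{sec:cov}, we construct bundles and morphisms from coverings.

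In Section~\ref{sec:main}, we prove Theorem~\ref{thm:A} and Theorem~\ref{thm:B}.

\subsection{Conventions}
Line bundles are holomorphic, and $\ddc=\frac{i}{2\pi}\partial\bar\partial$. We write $\NS(X)=\Pic(X)/\Pic^0(X)$. Throughout, $L$ is a variable line bundle on $X$ and
\[
\kappa:=1+\|L\|.
\]
The letter $C$ denotes constants which may change from line to line. They may depend on the cohomological degree and on all fixed data, but never on $L$, nor on the integer $m$ of Section~\ref{sec:comp}.

\section{Preliminaries}\label{sec:pre}
Let $\cN$ be a von Neumann algebra with a faithful normal tracial state. We write $\Tr$ for the induced trace on $M_d(\cN)$, so that $\Tr 1=d$. Put $\cH=L^2(\cN)$. The algebra $M_d(\cN)$ acts on $\cH^d$ on the left and $\cN$ acts on the right. Modules are right $\cN$-modules, and operators are bounded $\cN$-linear maps.

\subsection{Dimension}
L\"uck's dimension function $\dim_{\cN}$ is defined on all modules and takes values in $[0,\infty]$. It is additive in short exact sequences, it is the supremum of its values on finitely generated submodules, and $\dim_{\cN}(p\cN^d)=\Tr p$ for every projection $p\in M_d(\cN)$. See \cite{Luc98}.

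Each element of $\cH/\cN$ is annihilated by projections of trace arbitrarily close to $1$. Hence $\dim_{\cN}(\cH/\cN)=0$, and
\[
\dim_{\cN}(p\cH^d)=\Tr p.
\]
The \emph{rank} of an operator is the dimension of its image. The rank is subadditive and does not increase under composition.

\subsection{The Fuglede--Kadison determinant}
For $T\in M_d(\cN)$, set
\[
\ell(T):=\lim_{\epsilon\to0+}\Tr\log(|T|+\epsilon)\in[-\infty,\infty).
\]
We need the following facts from \cite{FK52,Bro86}.
\begin{enumerate}
\item $\ell(ST)=\ell(S)+\ell(T)$.
\item If $T$ is block triangular, then $\ell(T)$ is the sum of the values of $\ell$ on the diagonal blocks.
\item If $\theta$ is a holomorphic map from a domain in $\mathbb{C}^n$ to the Banach space $M_d(\cN)$, then $\ell\circ\theta$ is plurisubharmonic or identically $-\infty$.
\end{enumerate}

\subsection{\texorpdfstring{$\cN$}{N}-bundles and their cohomology}
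\begin{definition}
An \emph{$\cN$-bundle} of rank $r$ on $X$ is a bundle with fiber $\cH^r$ whose transition functions are holomorphic maps to $\mathrm{GL}_r(\cN)$, for the norm topology. A \emph{morphism} between two such bundles is a bundle map given locally by holomorphic maps to $M_r(\cN)$. The trivial $\cN$-bundle is denoted by $\uH^r$.
\end{definition}

Fix finitely many $\cN$-bundles. A finite open cover $\fU=(U_i)$ of $X$ is \emph{admissible} if each $U_i$ is a coordinate ball, relatively compact in a larger coordinate ball on which these bundles are trivialized. For a tuple $I=(i_0,\ldots,i_q)$, put $U_I=U_{i_0}\cap\cdots\cap U_{i_q}$.

We choose frames of $L$ as follows. Let $\eta_1,\ldots,\eta_b$ be closed real $(1,1)$-forms representing a basis of $H^{1,1}_{\mathrm{BC}}(X,\mathbb{R})$. On each of the larger balls, fix smooth functions $\phi_j$ with $\ddc\phi_j=\eta_j$. The bundle $L$ has a Hermitian metric with curvature $\sum t_j\eta_j$, where $\sum|t_j|\leq C\kappa$. So on each ball it has a holomorphic frame of squared norm $\exp(-\sum t_j\phi_j)$. On $U_i\cap U_j$, the transition function between these frames is bounded by $e^{C\kappa}$. The same holds between members of two fixed admissible covers.

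Let $\cE$ be one of our $\cN$-bundles. For an open set $U$, let $A(U,L\otimes\cE)$ be the space of square-integrable holomorphic sections. Let $D^q(U,L\otimes\cE)$ be the space of $(0,q)$-forms $u$ such that $u$ and $\bar\partial u$ are square-integrable, with the graph norm. On $U_I$ we compute norms in the coordinates and frames of $U_{i_0}$. On $X$ we add the squared norms over a fixed admissible cover. A change of chart alters these norms by a factor of at most $e^{C\kappa}$. The action of $\cN$ on these Hilbert spaces respects adjoints, so orthogonal projections onto closed submodules are $\cN$-linear. We define
\begin{align*}
C^q(\fU,L\otimes\cE)&:=\bigoplus_{I=(i_0,\ldots,i_q)}A(U_I,L\otimes\cE),\\
h^q_{\cN}(L\otimes\cE)&:=\dim_{\cN}H^q\left(D^\bullet(X,L\otimes\cE)\right).
\end{align*}
The \v{C}ech differential is denoted by $\delta$. Cohomology always means kernel modulo image, without taking closures.

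We consider complexes and chain maps depending on $L$, in which all operators have norm at most $e^{C\kappa}$. Such a complex is \emph{tamely exact} if every cocycle $c$ has a primitive of norm at most $e^{C\kappa}\|c\|$. A chain map is a \emph{tame equivalence} if its cone is tamely exact. The two-out-of-three property, the five lemma for cones, and the acyclicity lemma for first quadrant double complexes all hold for these notions. Indeed, in each degree their proofs are diagram chases with a bounded number of steps, and each step costs a factor $e^{C\kappa}$.

If $\rho\colon K\to K'$ is a tame equivalence, then there is an operator on cocycles
\begin{equation}\label{eq:sigma}
\sigma\colon Z^q(K')\to Z^q(K),\qquad \|\sigma\|\leq e^{C\kappa},
\end{equation}
which induces $\rho^{-1}$ in cohomology. To define $\sigma c'$, view $c'$ as a cocycle of the cone and take the $K$-component of its primitive of minimal norm.

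\begin{lemma}\label{lma:leray}
Let $\fU$ and $\fV$ be admissible covers, with $\fV$ refining $\fU$.
\begin{enumerate}
\item The complexes $C^\bullet(\fU,L\otimes\cE)$ and $D^\bullet(X,L\otimes\cE)$ have isomorphic cohomology modules.
\item The refinement map $C^\bullet(\fU,L\otimes\cE)\to C^\bullet(\fV,L\otimes\cE)$ is a tame equivalence.
\item $h^q_{\cN}(L\otimes\uH^r)=r\,h^q(X,L)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Each $U_I$ is a bounded pseudoconvex open set in the coordinates of $U_{i_0}$. By H\"ormander's theorem \cite{Hor65}, the scalar complex
\[
0\to A(U_I)\to D^0(U_I)\to\cdots\to D^n(U_I)\to0
\]
is exact. It therefore has a bounded contraction, which we may tensor with $\cH^r$. On the other hand, if $(\chi_j)$ is a partition of unity subordinate to $\fU$, then $c\mapsto(\sum_j\chi_jc_{jI})_I$ is a contraction of
\[
0\to D^q(X,L\otimes\cE)\to\bigoplus_iD^q(U_i,L\otimes\cE)\to\bigoplus_{i,j}D^q(U_{ij},L\otimes\cE)\to\cdots
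\]
of norm at most $e^{C\kappa}$. So both $C^\bullet(\fU,L\otimes\cE)$ and $D^\bullet(X,L\otimes\cE)$ map by tame equivalences to the total \v{C}ech--Dolbeault complex. This proves (1). These maps commute with refinement, so (2) follows from the two-out-of-three property.

Taking $\cN=\mathbb{C}$ and using the Dolbeault theorem, we see that $C^\bullet(\fU,L)$ computes $H^\bullet(X,L)$. As this cohomology is finite-dimensional, the differentials have closed images. Thus $C^\bullet(\fU,L)$ is the orthogonal sum of its cohomology and a complex with a bounded contraction. Tensoring with $\cH^r$ gives (3).
\end{proof}

\section{The comparison theorem}\label{sec:comp}
In this section, $X$ is an arbitrary connected compact complex manifold.

\begin{theorem}\label{thm:comp}
Let $\cE$ be an $\cN$-bundle of rank $r$ on $X$. Assume that there is a morphism $\theta\colon\uH^r\to\cE$ which is invertible at some point. Then there is a constant $C$ such that
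\[
\left|h^q_{\cN}(L\otimes\cE)-r\,h^q(X,L)\right|\leq C(1+\|L\|)^{n-1}
\]
for all $q$ and all line bundles $L$.
\end{theorem}

\subsection{Local division}
Let $m\geq1$ be an integer. An operator depending on $L$ and $m$ is called \emph{negligible} if it is the sum of an operator of norm at most $2^{-m}e^{C\kappa}$ and an operator of rank at most $Cm^n/\kappa$. Negligible operators are stable under finite sums, and under composition on either side with operators of norm at most $e^{C\kappa}$.

Let $B\subset\mathbb{C}^n$ be the unit ball, and let $\rho\colon A(B,\cH^r)\to A(\frac12B,\cH^r)$ be the restriction.

\begin{lemma}\label{lma:local}
Let $\theta$ be a holomorphic map from a neighborhood of $\overline B$ to $M_r(\cN)$, with $\ell(\theta(0))>-\infty$. There is an operator $Q$ on $A(B,\cH^r)$ with $\|Q\|\leq e^{\kappa}$ such that $\rho(1-\theta Q)$ and $\rho(1-Q\theta)$ are negligible.
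\end{lemma}
\begin{proof}
Let $P$ be the orthogonal projection onto the polynomials of degree less than $m$. The normalized monomials identify its image with $\cH^{rd}$, where $d=\binom{m+n-1}{n}\leq m^n$. The kernel of $P$ consists of the functions vanishing to order at least $m$ at $0$. Setting $\Theta=P\theta P$, we therefore have
\[
P\theta=\Theta P,\qquad\|\rho(1-P)\|\leq2^{-m}.
\]

If the monomials are ordered by degree, then $\Theta\in M_{rd}(\cN)$ is block triangular with all diagonal blocks equal to $\theta(0)$. Moreover, $\|\Theta\|\leq\sup_B\|\theta\|$. Let $p$ be the spectral projection of $|\Theta|$ for the interval $[0,e^{-\kappa})$. Then
\[
d\,\ell(\theta(0))=\ell(\Theta)\leq-\kappa\Tr p+rd\log^+\sup_B\|\theta\|.
\]
It follows that $\Tr p\leq Cm^n/\kappa$.

Since $M_{rd}(\cN)$ is a finite von Neumann algebra, we can write $\Theta=u|\Theta|$ with $u$ unitary. Put $G=|\Theta|^{-1}(1-p)u^*$, where the inverse is taken on the image of $1-p$. Then
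\[
\|G\|\leq e^{\kappa},\qquad1-G\Theta=p,\qquad1-\Theta G=upu^*.
\]
The operator $Q=GP$ satisfies
\begin{align*}
1-\theta Q&=(1-P)(1-\theta Q)+upu^*P,\\
1-Q\theta&=(1-P)+pP.
\end{align*}
After composing with $\rho$, the first term in each line has norm at most $2^{-m}e^{C\kappa}$. The second has rank at most $\Tr p$.
\end{proof}

\subsection{The global estimate}
\begin{proof}[Proof of Theorem~\ref{thm:comp}]
For an admissible cover $\fU$, consider the cone of $\theta$:
\begin{gather*}
K^q(\fU):=C^q(\fU,L\otimes\cE)\oplus C^{q+1}(\fU,L\otimes\uH^r),\\
\mathrm{d}(g,f):=(\delta g+\theta f,-\delta f).
\end{gather*}
By Lemma~\ref{lma:leray}, the long exact sequence of the cone and the additivity of $\dim_{\cN}$, it suffices to prove that
\begin{equation}\label{eq:cone}
\dim_{\cN}H^q(K^\bullet(\fU))\leq C\kappa^{n-1},\qquad-1\leq q\leq n.
\end{equation}

\textbf{Step 1}. We choose two refinements, independent of $L$.

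In local frames, $\ell\circ\theta$ is plurisubharmonic or identically $-\infty$, and a change of frame alters it by a locally bounded function. It is finite at one point, and $X$ is connected. So it is finite on a dense subset of $X$.

There is an admissible refinement $\fV=(V_j)$ of $\fU$, with refinement map $\iota$, having the following property. For each non-empty $V_J$, there is a coordinate ball $B_J\Subset U_{\iota(J)}$ such that $V_J\subset\frac12B_J$ and $\ell\circ\theta$ is finite at the center of $B_J$. To see this, choose an open cover $U_i'\Subset U_i$. There is a radius $r_0>0$ such that the ball of radius $r_0$ about any point of $U_I'$, in the coordinates of $U_{i_0}$, is relatively compact in $U_I$. Take for the $V_j$ balls contained in the sets $U_i'$, with diameter much smaller than $r_0$. Then center $B_J$ at a point of $V_J$ where $\ell\circ\theta$ is finite.

Choose a refinement $\fW$ of $\fV$ in the same way. Write $\rho$ and $\rho'$ for the two refinement maps on cochains. Applying Lemma~\ref{lma:local} on each $B_J$, we obtain operators
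\[
Q\colon C^j(\fU,L\otimes\cE)\to C^j(\fV,L\otimes\uH^r),\qquad\|Q\|\leq e^{C\kappa},
\]
such that $\rho-\theta Q$ and $\rho-Q\theta$ are negligible. Let $Q'$ be the corresponding operators for $\fV$ and $\fW$.

\textbf{Step 2}. We show that the map induced by $\rho'\rho$ on $H^q$ is also induced by a negligible operator on cocycles.

Let $c=(g,f)\in K^q(\fU)$ be a cocycle. Define
\[
(g',f'):=\rho c-\mathrm{d}(0,Qg)=(\rho g-\theta Qg,\ \rho f+\delta Qg).
\]
The operator $c\mapsto g'$ is negligible, and $c\mapsto f'$ has norm at most $e^{C\kappa}$. As $(g',f')$ is a cocycle, $\theta f'=-\delta g'$. Hence
\[
\rho'f'=(\rho'-Q'\theta)f'-Q'\delta g',
\]
so $c\mapsto\rho'f'$ is negligible too. The operator $Rc:=(\rho'g',\rho'f')$ has the required properties.

\textbf{Step 3}. We prove \eqref{eq:cone}.

By Lemma~\ref{lma:leray} and the five lemma, $\rho'\rho\colon K^\bullet(\fU)\to K^\bullet(\fW)$ is a tame equivalence. Take $\sigma$ as in \eqref{eq:sigma}. Let $Z$ be the Hilbert space of cocycles in $K^q(\fU)$. Then $\sigma R$ is an operator on $Z$ inducing the identity on $H^q$. Decompose $R$ as in the definition of negligibility, and compose both terms with the orthogonal projection onto cocycles and with $\sigma$. We find operators $S_1,S_2$ on $Z$ with
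\[
\sigma R=S_1+S_2,\qquad\|S_1\|\leq2^{-m}e^{C\kappa},\qquad\dim_{\cN}S_2(Z)\leq Cm^n/\kappa.
\]
Now take $m=\lceil C_1\kappa\rceil$, with $C_1$ independent of $L$ and so large that $\|S_1\|\leq\frac12$. Then $1-S_1$ is invertible on $Z$. For every $c\in Z$, the cocycles $(1-S_1)c$ and $S_2c$ are cohomologous. Therefore $S_2(Z)$ surjects onto $H^q(K^\bullet(\fU))$, and \eqref{eq:cone} follows.
\end{proof}

\section{Bundles and morphisms from coverings}\label{sec:cov}
Let $Y$ be a compact complex manifold and $\pi\colon\widetilde Y\to Y$ a Galois covering, possibly disconnected, with countable group $\Gamma$. Let $M$ be a Hermitian line bundle on $\widetilde Y$. Assume that each $\gamma\in\Gamma$ is lifted to a holomorphic isometry of $M$, and that the resulting maps $T_\gamma$ on sections satisfy
\begin{equation}\label{eq:proj}
T_1=\mathrm{id},\qquad T_\gamma T_g=c(\gamma,g)T_{\gamma g}
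\end{equation}
for constants $c(\gamma,g)$ of modulus one. We call this a \emph{projective action} of $\Gamma$ on $M$.

\subsection{The bundle of square-summable sections}
Define unitary maps of $\ell^2(\Gamma)$ on the standard basis by
\[
\lambda_\gamma\delta_g=c(\gamma,g)\delta_{\gamma g},\qquad R_h\delta_g=c(g,h)\delta_{gh}.
\]
They commute with each other, by the cocycle identity for $c$. Let $\cN$ be the commutant of the $\lambda_\gamma$. This is a twisted group von Neumann algebra, generated by the $R_h$, with trace $T\mapsto\langle T\delta_1,\delta_1\rangle$. We have $\cH=\ell^2(\Gamma)$, and the right action of $\cN$ is the action of the von Neumann algebra generated by the $\lambda_\gamma$.

Let $\cE_M$ be the bundle on $Y$ with fibers
\[
\cE_{M,y}:=\ell^2\left(\pi^{-1}(y),M\right).
\]
Over a small ball in $Y$, choose a holomorphic frame $e$ of $M$ on one sheet, and extend it by zero to the other sheets. Then $\delta_g\mapsto T_ge$ trivializes $\cE_M$ and carries $\lambda_\gamma$ to $T_\gamma$. Any other choice is locally of the form $\phi\,T_he$, with $\phi$ a nowhere vanishing holomorphic function on the base. The corresponding transition function is $\phi R_h$. So $\cE_M$ is an $\cN$-bundle of rank one.

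\subsection{Poincar\'e series}
\begin{proposition}\label{prop:theta}
Let $F$ be a Hermitian line bundle on $Y$, and let $s$ be a holomorphic section of $M\otimes\pi^*F$ with $|s|$ integrable on $\widetilde Y$. Then $\delta_g\mapsto T_gs$ defines a morphism
\[
\theta_s\colon\uH\to F\otimes\cE_M.
\]
It is invertible at $y\in Y$ if some $\tilde y\in\pi^{-1}(y)$ satisfies
\begin{equation}\label{eq:peak}
|s(\tilde y)|>\sum_{\gamma\neq1}|s(\gamma\tilde y)|.
\end{equation}
\end{proposition}
Here integrability refers to a volume form pulled back from $Y$.
\begin{proof}
Over a small ball $U$, trivialize $F$ and write $s=\sum_hs_hT_he$ with $s_h\in\cO(U)$. By the mean value inequality, $\sum_h\sup_K|s_h|<\infty$ for each compact $K\subset U$. By \eqref{eq:proj}, the map $\theta_s$ is given in this trivialization by $\sum_hs_hR_h$. This series converges in norm, locally uniformly, so it is a holomorphic map to $\cN$. Under \eqref{eq:peak}, its value at $y$ is a non-zero multiple of a unitary plus an element of strictly smaller norm. Hence it is invertible.
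\end{proof}

\section{Invariance and continuity of asymptotic cohomology}\label{sec:main}

\subsection{Flat twists}
The following statement needs no K\"ahler assumption.

\begin{theorem}\label{thm:torus}
Let $a\colon X\to A$ be a holomorphic map from a connected compact complex manifold to a complex torus. There is a constant $C$ such that
\[
\left|h^q(X,L\otimes a^*P)-h^q(X,L)\right|\leq C(1+\|L\|)^{n-1}
\]
for all $q$, all line bundles $L$ on $X$ and all $P\in\Pic^0(A)$.
\end{theorem}
\begin{proof}
Write $A=\mathbb{C}^N/\Gamma$. After a translation, we may assume that $a(x_0)=0$ for some $x_0\in X$. Let $\widetilde X=X\times_A\mathbb{C}^N$, with projections $\pi$ to $X$ and $z$ to $\mathbb{C}^N$.

For $t>0$, let $M$ be the trivial line bundle on $\widetilde X$ with the metric $|1|=e^{-t|z|^2/2}$. Writing $\langle z,\gamma\rangle=\sum z_i\bar\gamma_i$, we set
\[
(T_\gamma f)(\tilde x):=\exp\left(t\langle z(\tilde x),\gamma\rangle-\tfrac t2|\gamma|^2\right)f(\tilde x-\gamma).
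\]
This is a projective action, with $c(\gamma,g)=\exp(-it\operatorname{Im}\langle\gamma,g\rangle)$. The section $1$ is integrable. It satisfies \eqref{eq:peak} over $x_0$ as soon as
\[
\sum_{\gamma\in\Gamma\setminus\{0\}}e^{-t|\gamma|^2/2}<1.
\]
Fix such a $t$. Then Proposition~\ref{prop:theta} and Theorem~\ref{thm:comp} give
\begin{equation}\label{eq:first}
\left|h^q(X,L)-h^q_{\cN}(L\otimes\cE_M)\right|\leq C(1+\|L\|)^{n-1}
\end{equation}
for every $L$.

Each $P\in\Pic^0(A)$ is the flat bundle of a unitary character of $\Gamma$. Thus $\pi^*a^*P$ is trivial as a Hermitian holomorphic line bundle. The complexes
\[
D^\bullet(X,L\otimes\cE_M)\quad\text{and}\quad D^\bullet(X,L\otimes a^*P\otimes\cE_M)
\]
are therefore both identified with the $L^2$ Dolbeault complex of $\pi^*L\otimes M$ on $\widetilde X$. They differ only in their module structures: $\lambda_\gamma$ acts as $T_\gamma$ on the first and as $\chi(\gamma)T_\gamma$ on the second, for a unitary character $\chi$.

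Conjugation by the unitary $\delta_g\mapsto\chi(g)\delta_g$ sends $\lambda_\gamma$ to $\chi(\gamma)\lambda_\gamma$ and preserves the trace. So the two module structures differ by a trace-preserving automorphism of $\cN$. Such an automorphism does not change $\dim_{\cN}$, whence
\[
h^q_{\cN}(L\otimes a^*P\otimes\cE_M)=h^q_{\cN}(L\otimes\cE_M).
\]
Since $\|L\otimes a^*P\|=\|L\|$, we conclude by applying \eqref{eq:first} to $L$ and to $L\otimes a^*P$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Let $a\colon X\to A$ be the Albanese map. The Hodge decomposition holds on $X$, so $a^*\colon H^1(A,\cO_A)\to H^1(X,\cO_X)$ is an isomorphism. By the exponential sequence, $L'\cong L\otimes a^*P$ for some $P\in\Pic^0(A)$. Now \eqref{eq:A} follows from Theorem~\ref{thm:torus}. Applying it to $L^k$ and $L'^k$, we obtain $\widehat h^q(X,L)=\widehat h^q(X,L')$.
\end{proof}

\subsection{Arbitrary twists}
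In this subsection, $Y\to X$ is as in Theorem~\ref{thm:B}, with $Y$ connected. Note that $X$ lies in the Fujiki class by \cite{Var89}.

\begin{proposition}\label{prop:twist}
For each line bundle $F$ on $X$, there is a constant $C_F$ such that
\[
\left|h^q(X,L\otimes F)-h^q(X,L)\right|\leq C_F(1+\|L\|)^{n-1}
\]
for all $q$ and all line bundles $L$.
\end{proposition}
\begin{proof}
We use the same letters for line bundles on $X$ and their pull-backs.

\textbf{Step 1}. We reduce to a finite flat map.

By Hironaka's flattening theorem \cite{Hir75} and resolution of singularities, there is a modification $X'\to X$ with $X'$ smooth, such that the strict transform $Y'\subset Y\times_XX'$ is flat over $X'$. Write $f\colon Y'\to X'$ and $\mu\colon Y'\to Y$ for the projections. Then $f$ is finite, and $f_*\cO_{Y'}$ is locally free of some rank $r$. We have $h^q(X',L)=h^q(X,L)$, and the norm of $L$ on $X'$ is at most $C\|L\|$. So we may compute all cohomology groups on $X'$.

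Fix a general point $x_0\in X'$. Then $f$ is \'etale over $x_0$, and $\mu(f^{-1}(x_0))$ consists of $r$ distinct points $y_1,\ldots,y_r$ of $Y$.

\textbf{Step 2}. We construct sections on the universal covering $\pi\colon\widetilde Y\to Y$.

After scaling, we have a K\"ahler form $\omega$ on $Y$ with integral periods on spheres. By the Hurewicz theorem, $\pi^*\omega$ has integral periods. So it is the Chern form of a Hermitian holomorphic line bundle $M_0$ on $\widetilde Y$. As $\widetilde Y$ is simply connected, $M_0$ is unique up to holomorphic isometry, and its holomorphic isometries over the identity are constants. Hence $\Gamma=\pi_1(Y)$ acts projectively on $M_0$ and on its powers.

Choose a quasi-plurisubharmonic function $\psi$ on $Y$ which is smooth away from the $y_i$ and equals $n\log|w|^2$ in coordinates $w$ centered at each $y_i$. Fix smooth metrics on $F$ and $K_Y$. Take $j$ so large that, in terms of Chern forms,
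\[
j\omega+c_1(G\otimes K_Y^{-1})+\ddc\psi\geq\omega\qquad\text{for }G=\cO_Y\text{ and }G=F.
\]
Choose $\tilde y_i\in\pi^{-1}(y_i)$. Let $v$ be a smooth section of $M_0^j\otimes G$, supported in a small ball about $\tilde y_i$, and holomorphic and non-zero near $\tilde y_i$. The metric $\pi^*\omega$ is complete. By the $L^2$ estimates of \cite[Th\'eor\`eme~5.1]{Dem82}, we can solve $\bar\partial u=\bar\partial v$ with $|u|^2e^{-\psi\circ\pi}$ integrable. Then $u$ is holomorphic near each pole of $\psi\circ\pi$ and vanishes there. Thus $t_i^G:=v-u$ is a square-integrable holomorphic section. It is non-zero at $\tilde y_i$ and vanishes at all other points of $\pi^{-1}\{y_1,\ldots,y_r\}$.

Put $M=M_0^{2j}$. The product $t_i^Gt_i^{\cO_Y}$ is an integrable section of $M\otimes G$. By Proposition~\ref{prop:theta}, it defines a morphism
\[
\theta_i^G\colon\uH\to G\otimes\cE_M
\]
on $Y$, which is invertible at $y_i$ and zero at $y_l$ for $l\neq i$.

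\textbf{Step 3}. We push these morphisms down to $X'$.

The direct image $\cE:=f_*\mu^*\cE_M$ is an $\cN$-bundle of rank $r$. Indeed, each point of $X'$ has a neighborhood $U$ on which $f_*\cO_{Y'}$ is free, and such that $\mu(f^{-1}(U))$ lies in a disjoint union $V$ of balls on which $\cE_M$ is trivial. Multiplication on $f_*\cO_{Y'}$ defines a continuous algebra homomorphism $\cO(V)\to M_r(\cO(U))$. It extends to holomorphic functions with values in $\cN$ by taking completed tensor products. The same construction on overlaps gives the transition functions of $\cE$, and it turns each $\theta_i^G$ into a holomorphic column with entries in $\cN$.

For $G=\cO$ and $G=F$, we thus obtain a morphism
\[
\theta^G=(\theta_1^G,\ldots,\theta_r^G)\colon\uH^r\to G\otimes\cE.
\]
We have $\cE_{x_0}=\bigoplus_i\cE_{M,y_i}$. By Step~2, $\theta^G(x_0)$ is diagonal with invertible entries. Apply Theorem~\ref{thm:comp} to $\theta^F$ and the line bundle $L$, and then to $\theta^{\cO}$ and the line bundle $L\otimes F$:
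\begin{align*}
\left|h^q_{\cN}(L\otimes F\otimes\cE)-r\,h^q(X',L)\right|&\leq C\kappa^{n-1},\\
\left|h^q_{\cN}(L\otimes F\otimes\cE)-r\,h^q(X',L\otimes F)\right|&\leq C\kappa^{n-1}.
\end{align*}
The proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Let $F_1,\ldots,F_s$ be line bundles whose classes generate $\NS(X)$. Since $X$ lies in the Fujiki class, $H^{1,1}_{\mathrm{BC}}(X,\mathbb{R})$ embeds in $H^2(X,\mathbb{R})$. So the map $\NS(X)\to H^{1,1}_{\mathrm{BC}}(X,\mathbb{R})$ has finite kernel and discrete image. We can therefore write
\[
L'\cong L\otimes P\otimes F_1^{m_1}\otimes\cdots\otimes F_s^{m_s},\qquad\sum_i|m_i|\leq C\left(1+\|L'\otimes L^{-1}\|\right),
\]
with $P\in\Pic^0(X)$. Pass from $L$ to $L'$ one factor at a time. All intermediate line bundles have norm at most $C(1+\|L\|+\|L'\|)$. Adding the estimates of Theorem~\ref{thm:A} and Proposition~\ref{prop:twist}, we get \eqref{eq:B}.

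Taking $L'=\cO_X$ in \eqref{eq:B} shows that $\widehat h^q$ is finite. Applying \eqref{eq:B} to $L^k$ and $L'^k$, we find
\begin{equation}\label{eq:lip}
\left|\widehat h^q(X,L)-\widehat h^q(X,L')\right|\leq C\|L'\otimes L^{-1}\|\left(\|L\|+\|L'\|\right)^{n-1}.
\end{equation}
In particular, $\widehat h^q$ depends only on the real Chern class. For fixed integers $0\leq i<d$, \eqref{eq:B} also gives
\[
h^q(X,L^{dk+i})=h^q(X,L^{dk})+O(k^{n-1}),
\]
so that $\widehat h^q(X,L^d)=d^n\,\widehat h^q(X,L)$. Hence $\widehat h^q$ extends by homogeneity to $\NS(X)_{\mathbb{Q}}$, where \eqref{eq:lip} remains valid. It then extends by continuity to a locally Lipschitz homogeneous function on $\NS(X)_{\mathbb{R}}$.
\end{proof}

\end{document}
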